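\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\def\co{\mathrm{conv}}
\def\E{\mathbb{E}}
\def\N{\mathcal{N}}
\def\B{\mathcal{B}}

\title{On the minimum number of full triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a planar point set in general position with $h$ convex hull vertices and $m$ interior points has at least $\sum_j(-1)^j\binom mj c_{h+m-2-j}$ full triangulations, where $c_k$ are the Catalan numbers. This is best possible whenever $m\le h$, and we find all sets that attain it. The result refines the Catalan bound for partial triangulations and confirms the double circle conjecture for sets with at least half of their points on the hull. For arbitrary $n$-point sets we raise the lower bound from $\Omega(2.631^n)$ to $\Omega((3+\varepsilon)^n)$.
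\end{abstract}

Throughout, $M$ is a set of $n\ge3$ points in the plane, no three on a line. We write $h$ for the number of vertices of $\co(M)$ and $m=n-h$ for the number of the remaining, {\it interior}, points. A triangulation of $\co(M)$ with vertices in $M$ is called {\it partial}, and it is called {\it full} if it uses every point of $M$. It is {\it regular} if it is the projection of the lower convex hull of some lifting of $M$ to $\mathbb R^3$. Let $t(M)$ be the number of full triangulations of $M$, and let $r(M)\le t(M)$ be the number of regular ones among them.

Let $c_k=\frac1{k+1}\binom{2k}k$. Answering a question of Welzl, Kupavskii, Volostnov and Yarovikov \cite[Theorem~1]{KVY} proved that $M$ has at least $c_{n-2}$ partial triangulations, with equality precisely for the following sets.

\begin{defin}
An interior point $P$ is {\it close} to a side $QR$ of $\co(M)$ if it lies in the triangle $QRU$ for every $U\in M\setminus\{P,Q,R\}$. If all interior points are close to sides, then $M$ is {\it quasi-convex}.
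\end{defin}

Two points cannot be close to the same side, so quasi-convex sets have $m\le h$. All values $m\le h$ occur: put $m$ points just inside the midpoints of distinct sides of a convex $h$-gon. A quasi-convex set with $m=h$ is a {\it double circle}. Fern\'andez and Santos \cite{FS} later showed that the bound $c_{n-2}$ holds already for regular partial triangulations, and they extended it to the face numbers of secondary polytopes.

Much less is known about full triangulations. The central problem is the following; see \cite{AK,AHN}, which also propose an extremal set for odd $n$.

\begin{conj}
For even $n\ge 6$, the double circle has the fewest full triangulations among all $n$-point sets in general position.
\end{conj}

The double circle has $\Theta(12^{n/2}n^{-3/2})$ full triangulations, where $\sqrt{12}\approx 3.464$; see Hurtado and Noy \cite{HN} for an exact formula and \cite{BFGK} for precise asymptotics. The general lower bound was raised from $\Omega(2.33^n)$ \cite{AHN} to $\Omega(2.43^n)$ \cite{SSW}, and then to $\Omega(2.631^n)$ by Aichholzer, Alvarez, Hackl, Pilz, Speckmann and Vogtenhuber \cite{A+}. To our knowledge this is still the record (cf.\ \cite{BFGK}). The paper \cite{A+} also determines the minimum for $n\le15$ and shows that, among generalized configurations of points, the minimizers have at most $n/2$ hull vertices.

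In this note we show that the theorem of \cite{KVY} holds for each vertex set separately. For $h\ge2$ and $m\ge0$ put
$$W_{h,m}=\sum_{j=0}^m(-1)^j\binom mj c_{h+m-2-j}.$$
For $m=h$ this is the formula of \cite{HN} for the double circle. We will see that $W_{h,m}=\Theta(4^h3^mn^{-3/2})$ uniformly in $h\ge3$ and $m\ge 0$.

\begin{theorem}\label{thm1}
If $M$ has $h$ hull vertices and $m$ interior points, then
$$t(M)\ge r(M)\ge W_{h,m}.$$
We have $t(M)=W_{h,m}$ if and only if $M$ is quasi-convex. In particular, $W_{h,m}$ is the exact minimum of both $t$ and $r$ for all $m\le h$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] For each $k$, at least $\binom mkW_{h,k}$ regular partial triangulations of $M$ use exactly $k$ interior points. These lower bounds sum to $c_{n-2}$.
\item[(ii)] If $n\ge6$ is even and $h\ge n/2$, then $M$ has at least as many full triangulations as a double circle, with equality only if $M$ is one.
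\item[(iii)] Every $n$-point set has at least $W_{3,n-3}=\Theta(3^nn^{-3/2})$ regular full triangulations. (This is the Motzkin number with index $n-3$.)
\end{enumerate}
\end{corollary}

Part (i) contains the Catalan bounds of \cite{KVY} and \cite{FS} for triangulations. The base $3$ in part (iii) is not optimal for $t(M)$.

\begin{theorem}\label{thm2}
There is an absolute constant $\varepsilon>0$ such that every set of $n$ points in general position has $\Omega((3+\varepsilon)^n)$ full triangulations.
\end{theorem}

Our $\varepsilon$ is very small, and we do not compute it. We do not prove the conjecture for $h<n/2$.

Section~\ref{sec1} proves the inequality in Theorem~\ref{thm1}, Section~\ref{sec2} treats the case of equality, and Section~\ref{sec3} uses both to prove Theorem~\ref{thm2}. The idea of cutting $M$ along rays from a hull vertex comes from \cite{KVY}, and the proof of regularity follows \cite{FS}. In those papers some choices of rays leave points unused. The new step is to compare triangulations with noncrossing partitions and to trade each such point for a singleton block.

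\section{Proof of the lower bound}\label{sec1}

A partition of a linearly ordered set is {\it noncrossing} if there are no $a<b<c<d$ with $a,c$ in one block and $b,d$ in another. A $k$-element set has $c_k$ noncrossing partitions \cite{Kr}. A {\it singleton} is an element that forms a block by itself.

\begin{lemma}\label{lemW}
Mark any $m$ elements of an ordered set of size $h+m-2$. Then $W_{h,m}$ is the number of its noncrossing partitions with no marked singleton. For $(h,m)\ne(2,1)$ we have $W_{h,m}\ge1$ and, with absolute implied constants,
\begin{equation}\label{asy}
W_{h,m}=\Theta\big(4^h3^m(h+m)^{-3/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
There are $c_{h+m-2-j}$ noncrossing partitions in which $j$ given elements are singletons, so the first statement is inclusion--exclusion. The partition with at most one block shows that $W_{h,m}\ge1$ for $(h,m)\neq(2,1)$.

The standard formula $c_k=\frac1{2\pi}\int_0^4x^k\sqrt{(4-x)/x}\,dx$ gives
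$$W_{h,m}=\frac1{2\pi}\int_0^4x^{h-2}(x-1)^m\sqrt{\frac{4-x}x}\,dx .$$
The interval $[0,1]$ contributes at most $1$ in absolute value. Put $n=h+m$. For $x=4-s\in[1,4]$ the square root is $\Theta(\sqrt s)$, and the ratio of $x^{h-2}(x-1)^m$ to $4^{h-2}3^m$ lies between $(1-s/3)^{n-2}$ and $(1-s/4)^{n-2}$. So $[1,4]$ contributes $\Theta(4^h3^mn^{-3/2})$. This proves \eqref{asy} for large $n$, and the finitely many other pairs are covered by $W_{h,m}\ge1$.
\end{proof}

For a point set $Q$ with $h'$ hull vertices and $m'$ interior points we write $W(Q)=W_{h',m'}$. For a two-point set we put $h'=2$, $m'=0$ and $t(Q)=r(Q)=1$. Note that $W(Q)\ge1$ in all cases.

Fix a vertex $A$ of $\co(M)$. Apply a projective transformation that sends to infinity a line meeting $\co(M)$ only in $A$. This preserves convexity and crossings, and lets us picture $A$ infinitely high above the other points, with the rays from $A$ vertical. Let $P_0,P_1,\dots,P_{N+1}$ be the other points from left to right, where $N=n-3$. The hull vertices of $M$ other than $A$ are the vertices of the lower hull of these points. Call an index $j\in[N]=\{1,\dots,N\}$ {\it red} if $P_j$ is an interior point of $M$, and {\it black} otherwise.

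For $I=[i,k]$ with $0\le i<k\le N+1$, define the {\it piece} $M[I]=\{P_i,\dots,P_k\}$. The {\it inner} indices of $I$ are $i+1,\dots,k-1$. An inner index $j$ is a {\it peak} of $I$ if $P_j$ is a vertex of the upper hull of $M[I]$. An index $j\in[N]$ is {\it low} if $P_j$ lies below the segment $P_{j-1}P_{j+1}$. Black indices are low, and a low index is never a peak.

The {\it gaps} of a set $S\subseteq[N]$ are the intervals $[i,k]$ between consecutive elements of $S\cup\{0,N+1\}$. An element of $S$ is {\it bad} if it is a peak of the union of the two gaps adjacent to it, and $S$ is {\it good} if it has no bad elements. Let $L_S$ be the polygonal line formed by the upper hulls of the pieces $M[I]$, where $I$ runs over the gaps of $S$. All products below are over the gaps $I$ of $S$.

\begin{lemma}\label{lemcut}
We have
$$t(M)\ge\sum_{S\ \mathrm{good}}\ \prod_I t(M[I])\qquad\text{and}\qquad r(M)\ge\sum_{S\ \mathrm{good}}\ \prod_I r(M[I]).$$
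\end{lemma}

\begin{proof}
Take a good $S$ and a full triangulation $T_I$ of each piece. Join $A$ to all vertices of $L_S$, and extend the resulting plane graph to a full triangulation $T$ of $M$. No point $P_j$ lies above $L_S$, so $L_S$ is the link of $A$ in $T$.

At each peak of a gap, $L_S$ turns downwards. At $P_j$ with $j\in S$ it turns upwards: otherwise the upper hulls of the two adjacent pieces would form one concave chain, and $j$ would be bad. Hence $T$ determines $S$, and then it determines all the $T_I$. This proves the first inequality.

For the second one we show that $T$ can be chosen regular if all $T_I$ are regular. We return to the original coordinates and use the following fact \cite[Lemma~2.3.16]{DRS}. If $\alpha,\omega$ are height functions on $M$ and $\eta>0$ is small enough, then the subdivision induced by $\alpha+\eta\omega$ is obtained from the one induced by $\alpha$ by subdividing each cell according to $\omega$.

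For $j\in S$ let $\lambda_j$ be a nonzero affine function vanishing on the line $AP_j$, and put $\alpha=\sum_{j\in S}|\lambda_j|$. For a gap $I=[i,k]$, the function $\alpha$ agrees with an affine function on the angle $P_iAP_k$ and exceeds it at all points of $M$ outside this angle. So $M[I]\cup\{A\}$ is a cell of the subdivision induced by $\alpha$.

Heights that induce $T_I$ can be made zero at $P_i$ and $P_k$ by adding an affine function. Different pieces share only such endpoints, so a single function $\omega$ induces all the $T_I$. Take $\omega(A)$ very large. Then on $M[I]\cup\{A\}$ the function $\omega$ induces $T_I$ together with the triangles that join $A$ to the upper hull of $M[I]$. This survives a small perturbation, so we may assume that $\omega$ is generic. Now $\alpha+\eta\omega$ induces a regular full triangulation that contains all $T_I$ and in which the link of $A$ is $L_S$.
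\end{proof}

We turn to partitions. A singleton is {\it covered} if some block has elements on both sides of it. Let $\B(I)$ be the set of noncrossing partitions of the inner indices of $I$ in which every red singleton is a peak of $I$ and is not covered. Put $b(I)=|\B(I)|$.

There are $|M[I]|-2$ inner indices, and they include all interior points of the piece $M[I]$. Marking these points in Lemma~\ref{lemW}, we see that $W(M[I])$ counts the noncrossing partitions of the inner indices in which no interior point of the piece is a singleton. Interior points of the piece are red and are not peaks. Therefore
\begin{equation}\label{bW}
b(I)\le W(M[I]).
\end{equation}

Let $\N$ be the set of noncrossing partitions of $\{0,1,\dots,N\}$ with no red singleton, where $0$ is not red. By Lemma~\ref{lemW}, $|\N|=W_{h,m}$. For $\pi\in\N$ let $\{0\}\cup S_0(\pi)$ be the block of $0$, with $S_0(\pi)\subseteq[N]$. Every other block lies inside one gap of $S_0(\pi)$. Starting from $S=S_0(\pi)$, repeat the following step while $S$ is not good:
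\begin{center}
{\it remove the smallest bad element from $S$ and make it a singleton.}
\end{center}
Let $S(\pi)$ be the good set obtained at the end.

\begin{lemma}\label{leminj}
For every good $S$, at most $\prod_I b(I)$ partitions $\pi\in\N$ have $S(\pi)=S$. Moreover, the low elements of $S_0(\pi)$ belong to $S(\pi)$, and the peaks of a gap of $S_0(\pi)$ are peaks of the gap of $S(\pi)$ containing it.
\end{lemma}

\begin{proof}
Consider a step that removes $j$ and merges the gaps $[i,j]$ and $[j,k]$. The index $j$ is a peak of $[i,k]$, so it is not low, and in particular it is red. The upper hull of $M[i,k]$ passes through $P_j$, so it is the union of the upper hulls of $M[i,j]$ and $M[j,k]$. Thus the peaks of the two old gaps are peaks of the new one. This proves the second sentence.

The step places the partitions of the two old gaps side by side, with the singleton $j$ between them. So $j$ is not covered, and no other singleton becomes covered. Initially there are no red singletons. By induction on the steps, every gap $I$ of the current set carries a partition from $\B(I)$.

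Finally, the red singletons present at the end are exactly the removed indices. Returning them to the block of $0$ restores $\pi$. Hence $\pi$ is determined by $S(\pi)$ and one element of $\B(I)$ for each of its gaps.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm1}]
We use induction on $n$, starting from two-point sets. All pieces have fewer than $n$ points. By Lemma~\ref{leminj}, \eqref{bW}, the induction hypothesis and Lemma~\ref{lemcut},
\begin{equation}\label{chain}
W_{h,m}\le\sum_S\prod_I b(I)\le\sum_S\prod_I W(M[I])\le\sum_S\prod_I r(M[I])\le r(M),
\end{equation}
where $S$ runs over the good sets.
\end{proof}

\section{Extremal sets: end of the proof of Theorem~\ref{thm1}}\label{sec2}

In Lemma~\ref{lemW}, classify all noncrossing partitions by the set of marked elements that are not singletons. This gives
\begin{equation}\label{sum}
\sum_{k=0}^m\binom mkW_{h,k}=c_{h+m-2}.
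\end{equation}
A partial triangulation of $M$ is a full triangulation of a subset containing all hull vertices. If $M$ is quasi-convex, then it has exactly $c_{n-2}$ partial triangulations \cite[Theorem~1]{KVY}. By \eqref{sum}, our inequality must then be an equality for each such subset, and in particular $t(M)=W_{h,m}$. It remains to prove the converse.

\begin{lemma}\label{lemeq}
If $t(M)=W_{h,m}$, then $M$ is quasi-convex.
\end{lemma}

\begin{proof}
The chain \eqref{chain} remains true with $t$ in place of $r$, and now it consists of equalities. Since all numbers $W(M[I])$ are positive, we obtain the following for every good $S$.
\begin{itemize}
\item[(a)] Every gap $I$ of $S$ has $b(I)=W(M[I])$.
\item[(b)] Every full triangulation in which the link of $A$ is $L_S$ is one of those built from $S$ in Lemma~\ref{lemcut}. So it contains all sides of the convex hulls of the pieces.
\end{itemize}
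Let $P=P_j$ be an interior point of $M$. We show that it is close to a side.

Suppose first that $j$ is a peak of $I=[0,N+1]$, the only gap of the good set $S=\varnothing$. If $1<j<N$, then the partition of $[N]$ into $\{j\}$ and one further block is counted by $W(M[I])$. It is not counted by $b(I)$, since $j$ is covered, and this contradicts (a). So by symmetry we may assume that $j=1$. Then $P_1$ lies above the segment $P_0P_l$, and hence in the triangle $AP_0P_l$, for every $l\ge2$. Thus $P$ is close to $AP_0$.

Now suppose that $j$ is not a peak of $[0,N+1]$, so that $S=\{j\}$ is good. Let $DE$ be the side of $\co(M)$ lying below $P$, with $D$ on the left. Put $Q=M[0,j]$.

\begin{claim}
If a point $U\in M\setminus\{A,D\}$ is to the left of $P$ and below the line $EP$, then $U$ is a vertex of the lower hull of $Q$ strictly between $D$ and $P$.
\end{claim}

Indeed, the segment $UE$ passes below $P$. Apart from its endpoints, it therefore lies below the path $UPE$, and hence below $L_S$. So some full triangulation contains $UE$ and has $L_S$ as the link of $A$. Since $E\notin\co(Q)$, property (b) shows that $UE$ avoids the interior of $\co(Q)$. If $U$ were not on the lower hull of $Q$, the segment would enter this interior near $U$. If $U$ were to the left of $D$, the point of the segment directly above $D$ would be in this interior. The claim follows.

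Assume that $P$ is not close to $DE$. A point above both lines $DP$ and $EP$ forms with $D,E$ a triangle containing $P$. So some $U=P_l\notin\{D,E,P\}$ lies below one of these lines. By symmetry we may assume that $U$ is to the left of $P$. On that side the line $EP$ is the higher of the two, so the claim applies. Thus $l$ is an inner index of $[0,j]$ and is not a peak of it. It is red, because there are no hull vertices of $M$ between $D$ and $E$.

Partition $\{1,\dots,j-1\}$ into $\{l\}$ and at most one further block. This partition is not in $\B([0,j])$, so by (a) it is not counted by $W(Q)$. This is possible only if the further block consists of a single interior point $V$ of $Q$. In that case $Q$ is the triangle $P_0UP$ with $V$ inside, and $D=P_0$. But then $V$ is below the line $DP$, and hence below the line $EP$. By the claim, $V$ is a vertex of the lower hull of $Q$, a contradiction.
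\end{proof}

This completes the proof of Theorem~\ref{thm1}.

\begin{proof}[Proof of Corollary~\ref{cor}]
A regular triangulation of a subset containing all hull vertices is regular for $M$ as well: lift the omitted points very high. So (i) follows from Theorem~\ref{thm1} and \eqref{sum}.

Unmarking one element in Lemma~\ref{lemW} gives $W_{h+1,m-1}=W_{h,m}+W_{h,m-1}$ for $m\ge1$. So for fixed $n$ the number $W_{h,n-h}$ strictly increases with $h\ge3$. Together with Theorem~\ref{thm1} and \eqref{asy}, this gives (ii) and (iii).
\end{proof}

\section{Sets with a small hull: proof of Theorem~\ref{thm2}}\label{sec3}

We show that \eqref{chain} has some slack when $m$ is much larger than $h$, and that the slack accumulates in the induction. All implied constants in this section are absolute.

For an interval $I$, let $u=u(I)$ and $v=v(I)$ be the numbers of its red and black inner indices. Let $q=q(I)$ be the number of red inner indices that give vertices of $\co(M[I])$. Then $M[I]$ has $v+2+q$ hull vertices and $u-q$ interior points.

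\begin{lemma}\label{lemq}
There is an absolute integer $q_0\ge1$ such that $W(M[I])\ge(5/4)^qb(I)$ whenever $q\ge q_0$.
\end{lemma}

\begin{proof}
Given a partition in $\B(I)$, add a new element on the left and join it with all red singletons into one block. These singletons are not covered, so the result is noncrossing. It has no red singleton, and it determines the original partition. Hence $b(I)\le W_{v+3,u}$. By \eqref{asy},
$$W(M[I])=W_{v+2+q,\,u-q}=\Omega\big((4/3)^q\,W_{v+3,u}\big),$$
and the lemma follows.
\end{proof}

\begin{lemma}\label{lemprob}
Let $N\ge1$ and let $\pi$ be uniformly distributed in $\N$. Then $\E|S_0(\pi)|=O(1)$. If $0\le i<k\le N$ and $k-i\ne2$, then $[i,k]$ is a gap of $S_0(\pi)$ with probability $\Omega\big((i+1)^{-3/2}(k-i)^{-3/2}\big)$.
\end{lemma}

\begin{proof}
For a set $X$ of consecutive indices, let $w(X)$ be the product of a factor $4$ for each black index and a factor $3$ for each red one. By \eqref{asy}, $X$ has $\Theta\big(w(X)(|X|+1)^{-3/2}\big)$ noncrossing partitions with no red singleton, unless $X$ is a single red index. The same estimate holds, without exception, if one unrestricted element is put in front of $X$. In particular, $|\N|=\Theta\big(w([N])N^{-3/2}\big)$.

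The partitions with $j\in S_0(\pi)$ correspond bijectively to pairs consisting of a partition of $\{0,\dots,j-1\}$ and a partition of $\{j,\dots,N\}$, with $0$ and $j$ unrestricted: merge the blocks of $0$ and $j$. Hence
$$\Pr[j\in S_0(\pi)]=O\big(N^{3/2}j^{-3/2}(N+1-j)^{-3/2}\big),$$
and the sum over $j$ is $O(1)$.

Likewise, the partitions in which $[i,k]$ is a gap correspond to triples of partitions of $\{0,\dots,i-1\}$, $\{i+1,\dots,k-1\}$ and $\{k,\dots,N\}$, with $0$ and $k$ unrestricted. As $k-i\ne2$, their number is
$$\Theta\big(w([N])\,(i+1)^{-3/2}(k-i)^{-3/2}(N+1-k)^{-3/2}\big).$$
It remains to divide by $|\N|$ and use $N+1-k\le N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We find absolute constants $K\ge2$ (an integer) and $0<\delta\le1/20$ such that
\begin{equation}\label{goal}
t(M)\ge W_{h,m}\,e^{\delta(m/K-h)}
\end{equation}
for all $M$. This suffices: since $4e^{-\delta}\ge3e^{\delta/K}$, \eqref{asy} and \eqref{goal} give $t(M)=\Omega\big(n^{-3/2}(3e^{\delta/K})^n\big)$.

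We use induction on $n$. If $m\le Kh$, then \eqref{goal} follows from Theorem~\ref{thm1}; it is also trivial for two-point sets. So let $m>Kh$, and in particular $N>K$. Choose $\pi\in\N$ uniformly at random. For a gap $I$ of $S(\pi)$ put
$$g(I)=\ln\frac{t(M[I])}{b(I)}.$$
Here $b(I)\ge1$ by Lemma~\ref{leminj}, and $g(I)\ge0$ by \eqref{bW} and Theorem~\ref{thm1}. Lemmas~\ref{lemcut} and~\ref{leminj} give $t(M)\ge\sum_{\pi\in\N}\prod_Ie^{g(I)}$, where $I$ runs over the gaps of $S(\pi)$. By Jensen's inequality,
\begin{equation}\label{jensen}
\ln\frac{t(M)}{W_{h,m}}\ge\E\sum_Ig(I).
\end{equation}

Define the {\it surplus} of a gap by
$$s(I)=g(I)-\delta\,(u/K-v-2-2q_0).$$
The induction hypothesis for $M[I]$ gives
$$s(I)\ge\ln\frac{W(M[I])}{b(I)}-2\delta(q-q_0).$$
Using \eqref{bW} for $q<q_0$, and Lemma~\ref{lemq} with $\ln(5/4)>1/5$ for $q\ge q_0$, we obtain the first two of the following properties. The third is immediate from the definition.
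\begin{itemize}
\item[(s1)] We always have $s(I)\ge0$.
\item[(s2)] If $q\ge q_0$, then $s(I)\ge1/10$.
\item[(s3)] If $u\le K$, then $s(I)\ge g(I)+\delta v$.
\end{itemize}

The set $S=S(\pi)$ has $|S|+1$ gaps, and $\sum_Iu(I)\ge m-|S|$, $\sum_Iv(I)\le h$. Therefore
$$\sum_Ig(I)\ge\delta(m/K-h)-\delta(3+2q_0)(|S|+1)+\sum_Is(I).$$
By Lemma~\ref{lemprob}, $(3+2q_0)\,\E(|S|+1)\le C$ for an absolute constant $C$ that does not depend on $K$ or $\delta$. In view of \eqref{jensen}, it remains to prove that
\begin{equation}\label{surplus}
\E\sum_Is(I)\ge C\delta.
\end{equation}
By (s1), we may keep only one gap for each $\pi$. Put $R=4q_0+3$ and consider the indices $1,\dots,K-1$.

\medskip\noindent{\it Case 1: there are $q_0+1$ consecutive indices among them, none of which is low.}
Let these be the inner indices of $[i,k]$. The points $P_i,\dots,P_k$ form a concave chain, so all these indices are red peaks of $[i,k]$. By Lemma~\ref{lemprob}, $[i,k]$ is a gap of $S_0(\pi)$ with probability $\Omega(K^{-3})$. When this happens, Lemma~\ref{leminj} shows that the gap of $S(\pi)$ containing it has $q\ge q_0$. By (s2), the left side of \eqref{surplus} is $\Omega(K^{-3})$.

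\medskip\noindent{\it Case 2: Case 1 fails, and there are $R$ consecutive red indices among them.}
In this run, choose a low index $i$ among the first $q_0+1$ and a low index $k$ among the last $q_0+1$. The interval $I=[i,k]$ has $v=0$ and $2q_0+1\le u\le K$. With probability $\Omega(K^{-3})$ it is a gap of $S_0(\pi)$, and then it is also a gap of $S(\pi)$ by Lemma~\ref{leminj}.

If $q\ge q_0$, then $s(I)\ge1/10$. Otherwise $u-q>q+2$, so $M[I]$ has more interior points than hull vertices and is not quasi-convex. Then $t(M[I])>W(M[I])\ge b(I)$ by Theorem~\ref{thm1}. These are integers and $b(I)\le c_u\le4^K$, so (s3) gives $s(I)\ge\ln(1+4^{-K})$. Either way, the left side of \eqref{surplus} is $\Omega(K^{-3}4^{-K})$.

\medskip\noindent{\it Case 3: there are no $R$ consecutive red indices among them.}
Then for $l\le(K-1)/R$ the $l$-th black index $k_l$ exists and satisfies $k_l\le Rl$. The events that $[0,k_l]$ is a gap of $S_0(\pi)$ are disjoint. For $l\ge3$ the $l$-th event has probability $\Omega(l^{-3/2})$, because $R$ is an absolute constant. Black indices are low, so on this event $[0,k_l]$ is also a gap of $S(\pi)$. It has $v=l-1$ and $u\le K$, so its surplus is at least $\delta(l-1)$ by (s3). Hence the left side of \eqref{surplus} is at least
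$$\delta\cdot\Omega\Big(\sum_{3\le l\le(K-1)/R}l^{-1/2}\Big).$$

\medskip
The last sum tends to infinity with $K$. Fix $K$ so large that \eqref{surplus} holds in Case~3 for every $\delta$. Then fix $\delta\le1/20$ so small that it also holds in Cases~1 and~2. This proves \eqref{goal} and the theorem.
\end{proof}

\end{document}
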